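\documentclass[10pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{dsfont}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\cst}{\ifmmode\mathrm{C}^*\else{$\mathrm{C}^*$}\fi}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\tens}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\I}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}[1]{\widehat{#1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
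\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\C}{C}

\numberwithin{equation}{section}

\title[Polynomial growth and quantum subgroups]{Polynomial growth and quantum subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantum version of Gromov's theorem on groups of polynomial growth. A finitely generated rigid $\mathrm{C}^*$-tensor category has polynomial growth if and only if it is Morita equivalent to a category containing $\operatorname{Rep}K\boxtimes\operatorname{Hilb}_N^\omega$ with finite index. Here $K$ is a compact connected semisimple Lie group, $N$ is a finitely generated nilpotent group and $\omega$ is a $3$-cocycle. This determines, up to Morita equivalence and finite index, the representation categories of all compact matrix quantum groups whose duals have polynomial growth with respect to the Haar measure.

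If such a dual has no non-trivial finite quantum subgroups, then it has an open quantum subgroup of finite index which is a cocycle twist of $\widehat{K}\times{N}$. We also show that the degree of growth is always an integer, and that the only infinite simple categories of polynomial growth are the representation categories of compact simple Lie groups.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Quantum groups now come with a workable calculus of subgroups and homomorphisms. Closed quantum subgroups were analyzed in \cite{DKSS}. Kasprzak, Khosravi and So{\l}tan \cite{KKS} defined the image of a homomorphism and the quotient by its kernel, and they characterized open and compact quantum subgroups through integrability. For classical groups this calculus serves a structure theory whose deepest results \emph{produce} homomorphisms and subgroups from soft hypotheses. The model case is Gromov's theorem \cite{Gr}: a finitely generated group of polynomial growth has a nilpotent subgroup of finite index. The present paper establishes the quantum counterpart of that theorem.

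Growth of discrete quantum groups was introduced by Vergnioux \cite{Ve} and by Banica and Vergnioux \cite{BV}. They found a second source of polynomial growth besides nilpotent groups, namely duals of compact Lie groups. The Haar measure of a ball depends only on the representation category of the dual, so the natural setting is that of rigid \cst-tensor categories. Our main result (Theorem \ref{main}) says that there is no third source. A finitely generated category has polynomial growth if and only if some Morita equivalent category contains
\[
\Rep{K}\boxtimes\Hilb_N^\omega
\]
as a subcategory of finite index. Here $K$ is a compact connected Lie group with trivial center, $N$ is a finitely generated torsion free nilpotent group and $\omega\in{H^3(N,\TT)}$. No braiding, fiber functor or information on the fusion rules is assumed.

For a discrete quantum group without non-trivial finite quantum subgroups the Morita equivalence is not needed, and we obtain an open quantum subgroup of finite index which is a cocycle twist of $\hh{K}\times{N}$. It also follows that the Gelfand--Kirillov dimension of a compact matrix quantum group of Kac type is an integer or infinite. A further consequence is that the representation category of a compact connected Lie group with trivial center, such as $F_4$ or $E_8$, is determined by its fusion rules and dimensions.

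The closest earlier work known to us is \cite{BV} and the paper of D'Andrea, Pinzari and Rossi \cite{DPR}. These compute growth in examples and derive analytic consequences of polynomial growth, but do not give a structure theorem. The recognition theorems for representation categories in \cite{KW,TW} (see the survey \cite{NY3}) start from given fusion rules of classical type. They cover $q$-deformations, which our theorem does not: measured by the Haar measure, these have exponential growth.

The analytic half of our proof follows Kleiner's strategy for groups \cite{Kl}, which goes back to Colding and Minicozzi \cite{CM}. We also borrow ideas from \cite{Li,ST}. Harmonic functions on a tensor category are those of Neshveyev and Yamashita \cite{NY1}, and the cocycles which appear are of the kind studied by Popa, Shlyakhtenko and Vaes \cite{PSV}. The step with no classical precedent is Proposition \ref{symm}. It shows that a finite dimensional cocycle forces a \emph{symmetric} braiding, and this is where the compact Lie group comes from. Gromov's theorem for groups is used as an ingredient.

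The paper is arranged as follows. Section \ref{Prel} fixes notation and lists the results we quote. In Section \ref{Harm} we show that harmonic functions of linear growth exist and form a finite dimensional object. Section \ref{Lie} turns this object into either a grading by an infinite group or a tensor factor of the form $\Rep{L}$. Section \ref{Grad} contains the results on gradings needed for an induction on the degree of growth, and Section \ref{cons} contains the main theorem and its consequences. The Appendix discusses the classical case and proves an invariance formula used in Section \ref{Harm}.

\section{Preliminaries}\label{Prel}

\subsection{Tensor categories and growth}

A \emph{category} will mean a strict rigid \cst-tensor category with simple unit $\I$, direct sums and subobjects \cite{NTbook}. A \emph{subcategory} is full and closed under tensor products, conjugates, direct sums and subobjects. Equivalences are unitary and monoidal. We write $xy$ for $x\tens{y}$, and $I$ for a set of representatives of the irreducible objects. The category is \emph{finite} if $I$ is finite. We write $x\prec{y}$ if every irreducible component of $x$ occurs in $y$. The multiplicity of $y\in{I}$ in $xt$ is denoted by $N_{xt}^y$.

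Let $R_x\colon\I\to\bar{x}x$ and $\bar{R}_x\colon\I\to{x\bar{x}}$ be standard solutions of the conjugate equations. They define the dimension $d(x)$, the trace $\Tr_x$ and the normalized trace $\tr_x=\Tr_x/d(x)$. For $T\colon{a}\to{x}$ we put
\[
\|T\|_2^2=\tr_x(TT^*).
\]
Note that the normalization refers to the target. We have $\|T\tens1\|_2=\|T\|_2$ and $\|TS\|_2\leq\|T\|_2\|S\|$, and $\|T\|_2=\|T\|$ if $x$ is irreducible. The partial traces $\id\tens\tr_t$ and $\tr_t\tens\id$ are compressions by isometries. Hence they satisfy the Kadison inequality and are contractive for $\|\cdot\|_2$. The map $T\mapsto(\id\tens\tr_t)(T)\tens1_t$ is an orthogonal projection.

For $S\subset{I}$ let $m(S)=\sum_{x\in{S}}d(x)^2$. For a non-zero object $t$ the numbers
\[
p_t(x,y)=N_{xt}^y\frac{d(y)}{d(x)d(t)},\qquad{x,y}\in{I},
\]
form a stochastic matrix, and $d(x)^2p_t(x,y)=d(y)^2p_{\bar{t}}(y,x)$. Let $St$ be the set of components of the objects $xt$ with $x\in{S}$. Then
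\begin{equation}\label{meas}
m(S)\leq{m(St)}\leq{d(t)^2m(S)},
\end{equation}
and the same holds for $tS$. The first inequality follows from the last identity. The second follows from $\sum_{y\prec{xt}}d(y)\leq{d(x)d(t)}$.

A category $\cC$ is \emph{finitely generated} if there is an object $s$ such that every $x\in{I}$ satisfies $x\prec{s^n}$ for some $n$. We always take $s\cong\bar{s}$ and $\I\prec{s}$. The least such $n$ is denoted by $|x|$, and
\[
B_n=\{x\in{I}:|x|\leq{n}\},\qquad{V(n)}=m(B_n).
\]
We say that $\cC$ has \emph{polynomial growth} if $V(n)=O(n^D)$ for some $D$. Two functions $V$ and $V'$ describe \emph{the same growth} if $V'(n)\leq{CV(Cn)}$ and $V(n)\leq{CV'(Cn)}$ for some $C$. In this sense the growth does not depend on $s$. It does not increase on passing to a finitely generated subcategory.

\subsection{Finite index, gradings and Morita equivalence}\label{subsMor}

A subcategory $\cP\subset\cC$ has \emph{finite index} if there is $z\in\cC$ such that every $x\in{I}$ satisfies $x\prec{pz}$ for some $p\in\cP$. A \emph{grading} of $\cC$ by a group $\Gamma$ is a surjection $\deg\colon{I}\to\Gamma$ with $\deg{z}=\deg{x}\deg{y}$ whenever $z\prec{xy}$. The homogeneous components are denoted by $\cC_\gamma$, and $\cC_e$ is the \emph{neutral component}. If $x\in\cC_\gamma$ is non-zero, every $y\in\cC_\gamma$ satisfies $y\prec(y\bar{x})x$ with $y\bar{x}\in\cC_e$. In particular $\cC_e$ has finite index when $\Gamma$ is finite.

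A category is \emph{Morita equivalent} to $\cC$ if it is equivalent to the category ${}_A\cC_A$ of bimodules over a connected Q-system $A\in\cC$. This is an equivalence relation. If $\cC$ is graded and $A\in\cC_e$, then ${}_A\cC_A$ is graded by the same group and its neutral component is ${}_A(\cC_e)_A$.

\begin{lemma}\label{sameGrowth}
Suppose that $\cC$ is Morita equivalent to a finitely generated category $\cP$, or contains it with finite index. Then $\cC$ is finitely generated and has the same growth as $\cP$.
\end{lemma}

\begin{proof}
In the first case write $\cC={}_A\cP_A$, and let $e$ be $A$ regarded as a left $A$-module, so that $\bar{e}e=A$. Choose a generator $s$ of $\cP$ with $\bar{e}e\prec{s}$. Every irreducible bimodule is contained in some $ex\bar{e}$, and
\[
es^n\bar{e}\prec(es\bar{e})^n\prec{es^{2n}\bar{e}}.
\]
So $es\bar{e}$ generates $\cC$. The proof of \eqref{meas} applies to modules as well and gives $V_\cC(n)\leq{d(e)^4V_\cP(2n)}$. The reverse estimate follows by symmetry.

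In the second case we may assume $\I\prec{z}$. A generator of $\cP$ together with $z$ gives a generator $s$ of $\cC$. Choose $p\in\cP$ with $zs\prec{pz}$. Then $s^n\prec{zs^n}\prec{p^nz}$, and \eqref{meas} applies.
\end{proof}

\subsection{The center}\label{subsCen}

Objects of the center $\cZ(\cC)$ are pairs $(W,c)$ with $W\in\cC$ and $c$ a \emph{half-braiding}. This is a natural family of isomorphisms $c_x\colon{Wx}\to{xW}$ such that $c_{xy}=(1\tens{c_y})(c_x\tens1)$. We write $c_{W,x}$ when $W$ has to be indicated, and we call morphisms of $\cZ(\cC)$ \emph{central}. A natural multiplicative family with $c_\I=1$ is automatically invertible, because $c_x^{-1}$ is the image of $c_{\bar{x}}$ under Frobenius reciprocity.

We do not require half-braidings to be unitary. Thus $\cZ(\cC)$ is a rigid braided abelian category whose objects have finite length \cite{EGNO}, and it need not be semisimple. The \emph{unitary} objects, those with all $c_x$ unitary, form a braided rigid \cst-tensor category and are semisimple in $\cZ(\cC)$. The twist $\theta_W=(\Tr_W\tens\id)(c_{W,W})$ is natural with respect to central morphisms.

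For a connected Q-system $A$ the functor $W\mapsto{W\tens{A}}$ is a braided equivalence $\cZ(\cC)\to\cZ({}_A\cC_A)$ \cite{Sc}. Here $A$ acts on the left through the half-braiding. This functor preserves unitary objects \cite[Section 3]{NY2}.

\subsection{Representation categories of compact groups}\label{subsRep}

We use the Doplicher--Roberts theorem \cite{DR}: a category with a unitary symmetric braiding and trivial twist is equivalent, as a symmetric category, to $\Rep{K}$ for a compact group $K$.

Suppose that $\cC$ has a subcategory $\cK$ identified with $\Rep{L}$. For $x,y\in\cC$ let $[x,y]$ be the part of $y\bar{x}$ which lies in $\cK$. This is a finite dimensional $L$-module, and
\[
\Hom_L\bigl(W,[x,y]\bigr)=\Hom_\cC(Wx,y),\qquad{W}\in\cK.
\]
We write $w\mapsto{T(w)}$ for the map corresponding to $T\colon{Wx}\to{y}$. The product $[y,z]\tens[x,y]\to[x,z]$ is defined by letting $S(1\tens{T})$ correspond to $w_1\tens{w_2}\mapsto{S(w_1)T(w_2)}$. By the duality of \cite{DY}, $[x,x]$ is a \cst-algebra with an action of $L$. Moreover $y\mapsto[x,y]$ is an equivalence from the $\cK$-module category generated by $x$ onto the category of finite dimensional equivariant right $[x,x]$-modules.

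Let $x$ be irreducible and $L$ connected. The action on $[x,x]$ is then ergodic, so
\begin{equation}\label{matrix}
[x,x]=\End(\sigma_x)
\end{equation}
for an irreducible projective representation $\sigma_x$ of $L$. If $L$ is a semisimple Lie group, $\sigma_x$ is a representation of the universal cover $\widetilde{L}$. The module category generated by $x$ is then the category of representations of $\widetilde{L}$ on which $\ker(\widetilde{L}\to{L})$ acts by the same character as on $\sigma_x$. Under this identification an irreducible $y$ corresponds to $\sigma_y$, and $[y,y']=\Hom_\CC(\sigma_y,\sigma_{y'})$.

\subsection{Quantum groups}

Let $\GG$ be a compact quantum group and $\cC=\Rep\GG$. Finite generation of $\cC$ means that $\GG$ is a compact matrix quantum group. The number $m(S)$ is the Haar measure of the central projection of $\ell^\infty(\hh{\GG})$ defined by $S$, and the growth of $\hh{\GG}$ is by definition that of $\cC$. Subcategories of $\cC$ correspond to Baaj--Vaes subalgebras of $L^\infty(\GG)$. They therefore correspond to closed quantum subgroups of $\hh{\GG}$ \cite[Section 2.4]{KKS}, all of which are open.

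Polynomial growth forces $\GG$ to be of Kac type. Indeed, if the Woronowicz matrix of $x$ has an eigenvalue $\lambda>1$, then $x^n$ has a component of quantum dimension at least $\lambda^n$. In the Kac case $V(n)$ is the dimension of the span of products of at most $n$ matrix coefficients of $s$. So $V$ is the growth function of \cite{BV}, and its degree is the Gelfand--Kirillov dimension of $\Pol(\GG)$.

\section{Harmonic functions of linear growth}\label{Harm}

Throughout this section and the next, $\cC$ is an infinite category with generator $s$ and $V(n)=O(n^D)$. We write $p=p_s$.

\subsection{Functions on a category}

For $a\in\cC$ let $\cF(a)$ be the space of families $f_x\colon{ax}\to{x}$ natural in $x$. Such a \emph{function} is an arbitrary choice of $f_x$ for $x\in{I}$. In particular $\cF(\I)$ consists of scalar functions on $I$. For $T\colon{b}\to{a}$ define $fT\in\cF(b)$ by $(fT)_x=f_x(T\tens1)$. We call $f$ \emph{injective} if $fT=0$ implies $T=0$, and \emph{constant} if $f_x=f_\I\tens1_x$ for all $x$. Put
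\[
|f|(x)=\|f_x\|_2,\qquad\|f\|_n^2=\sum_{x\in{B_n}}d(x)^2|f|(x)^2,\qquad
Q_n(f)=\sum_{x\in{B_n}}d(x)^2(\id\tens\tr_x)(f_x^*f_x).
\]
Then $Q_n(f)$ is an increasing sequence of positive elements of $\End(a)$, and
\[
\Tr_aQ_n(f)=\|f\|_n^2,\qquad{Q_n(fT)}=T^*Q_n(f)T.
\]
The function $f$ is injective exactly when $Q_n(f)$ is invertible for large $n$.

For $t\in\cC$ let
\[
(\nabla_tf)_x=f_{xt}-f_x\tens1_t,\qquad\|\nabla_tf\|_n^2=\sum_{x\in{B_n}}d(x)^2\|(\nabla_tf)_x\|_2^2.
\]
We say that $f$ is \emph{harmonic} if $(\id\tens\tr_s)(f_{xs})=f_x$ for all $x$. It has \emph{linear growth} if $|f|(x)=O(1+|x|)$ on $I$. For harmonic $f$ and $x\in{I}$, Pythagoras' theorem gives
\begin{equation}\label{pyth}
\sum_{y\in{I}}p(x,y)|f|(y)^2=|f|(xs)^2=|f|(x)^2+\|(\nabla_sf)_x\|_2^2.
\end{equation}

The next lemma needs some care, since an irreducible $t\in{B_r}$ may occur in $s^r$ with exponentially small weight.

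\begin{lemma}\label{poinc}
For $f\in\cF(a)$ and $t\in{B_r}$ we have $\|\nabla_tf\|_n\leq{r\,d(s)^{1/2}}\|\nabla_sf\|_{n+r}$.
\end{lemma}

\begin{proof}
If $u\prec{s}$ is irreducible, then $\|\nabla_uf\|_n^2\leq{d(s)}\|\nabla_sf\|_n^2$. By induction on $r$ it therefore suffices to prove
\[
\|\nabla_zf\|_n\leq\|\nabla_tf\|_n+\|\nabla_uf\|_{n+k}\qquad\text{for }t\in{B_k},\ u,z\in{I},\ z\prec{tu}.
\]
Choose an isometry $v\colon{z}\to{tu}$. Then
\[
\|(\nabla_zf)_x\|_2\leq\|(1_x\tens{v^*})(\nabla_{tu}f)_x\|_2,\qquad(\nabla_{tu}f)_x=(\nabla_tf)_x\tens1_u+(\nabla_uf)_{xt}.
\]
For any family $T_x\colon{axtu}\to{xtu}$ we have
\[
\sum_{x\in{B_n}}d(x)^2\|(1_x\tens{v^*})T_x\|_2^2=\tr_z(v^*Xv),\qquad{X}=\sum_{x\in{B_n}}d(x)^2(\tr_x\tens\id)(T_xT_x^*).
\]
For $T_x=(\nabla_tf)_x\tens1_u$ the operator $X$ is the scalar $\|\nabla_tf\|_n^2$, because $t$ is irreducible. For $T_x=(\nabla_uf)_{xt}$ we apply the mirror image of Lemma \ref{slide} to the positive family equal to $(\nabla_uf)_y(\nabla_uf)_y^*$ on $B_{n+k}$ and to zero elsewhere. As $u$ is irreducible, this gives $X\leq\|\nabla_uf\|_{n+k}^2$. The Minkowski inequality ends the proof.
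\end{proof}

\begin{lemma}\label{cacc}
If $f$ is harmonic, then $\|\nabla_sf\|_{2R}\leq2R^{-1}\|f\|_{3R}$ for every integer $R\geq1$.
\end{lemma}

\begin{proof}
Write $g=|f|$, and let $x,y\in{I}$. If $v\colon{y}\to{xs}$ is an isometry, then $\|v^*f_{xs}\|_2=g(y)$. Also $\|v^*(f_x\tens1)\|_2=g(x)$, since $f_xf_x^*$ is a scalar. Summing over a decomposition of $xs$ we obtain
\begin{equation}\label{kato}
\sum_yp(x,y)\bigl(g(y)-g(x)\bigr)^2\leq\|(\nabla_sf)_x\|_2^2.
\end{equation}

Let $\varphi(x)$ be $1$ for $|x|\leq2R$, $0$ for $|x|\geq3R$, and affine in $|x|$ in between. Put $\kappa(x,y)=d(x)^2p(x,y)$, which is symmetric, and
\[
\mathcal{E}=\sum_xd(x)^2\varphi(x)^2\|(\nabla_sf)_x\|_2^2.
\]
By \eqref{pyth} and the symmetry of $\kappa$,
\[
\begin{split}
\mathcal{E}&=-\tfrac12\sum_{x,y}\kappa(x,y)\bigl(\varphi(y)^2-\varphi(x)^2\bigr)\bigl(g(y)^2-g(x)^2\bigr)\\
&\leq\sum_{x,y}\kappa(x,y)\,\varphi(x)|g(y)-g(x)|\cdot|\varphi(y)-\varphi(x)|\bigl(g(x)+g(y)\bigr).
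\end{split}
\]
If $\kappa(x,y)\neq0$, then $|\varphi(y)-\varphi(x)|\leq1/R$, and this difference vanishes unless $x,y\in{B_{3R}}$. The Cauchy--Schwarz inequality and \eqref{kato} now give $\mathcal{E}\leq\mathcal{E}^{1/2}\cdot2R^{-1}\|f\|_{3R}$.
\end{proof}

\subsection{Finite dimensionality}

Let $\cH(a)\subset\cF(a)$ be the space of harmonic functions of linear growth.

\begin{proposition}\label{findim}
There are an object $H\in\cC$ and an injective $h\in\cH(H)$ such that for every $a\in\cC$ each element of $\cH(a)$ equals $hT$ for a unique $T\colon{a}\to{H}$.
\end{proposition}

\begin{proof}
Linearly independent families in finitely many spaces $\cH(a)$ with $a\in{I}$ add up to an injective function on the corresponding direct sum. It therefore suffices to bound $d(a)$ uniformly over all objects $a$ which carry an injective $f\in\cH(a)$. Fix such an $f$ and write $Q_n=Q_n(f)$.

Let $1\leq{r}\leq{R}$, with $R$ so large that $Q_R$ is invertible. Put $g=fQ_{4R}^{-1/2}$, so that $Q_{4R}(g)=1$ and $\|g\|_{4R}^2=d(a)$. Define
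\[
(\Av_rg)_x=\frac{1}{V(r)}\sum_{t\in{B_r}}d(t)^2(\id\tens\tr_t)(g_{xt}).
\]
Let $x\in{B_R}$. We use the Kadison inequality, and then Lemma \ref{slide} for the family $g_y^*g_y$ cut off to $B_{4R}$. This gives
\[
(\Av_rg)_x^*(\Av_rg)_x\leq\frac{1}{V(r)}\sum_{t\in{B_r}}d(t)^2(\id\tens\tr_t)(g_{xt}^*g_{xt})\leq\frac{Q_{4R}(g)\tens1_x}{V(r)}=\frac{1}{V(r)}.
\]
Hence $\|\Av_rg\|_R^2\leq{V(R)/V(r)}$.

The difference $\Av_rg-g$ is a convex combination of partial traces of the $\nabla_tg$ with $t\in{B_r}$. By Lemmas \ref{poinc} and \ref{cacc},
\[
\|\Av_rg-g\|_R\leq{r\,d(s)^{1/2}}\|\nabla_sg\|_{2R}\leq2d(s)^{1/2}\frac{r}{R}\,d(a)^{1/2}.
\]

Put $\ell(n)=\tr_a(\log{Q_n})$. By Jensen's inequality and multiplicativity of determinants,
\[
\|g\|_R^2=\Tr_a\bigl(Q_{4R}^{-1/2}Q_RQ_{4R}^{-1/2}\bigr)\geq{d(a)}\,e^{\ell(R)-\ell(4R)}.
\]
Altogether we have
\begin{equation}\label{key}
d(a)\,e^{\ell(R)-\ell(4R)}\leq2\,\frac{V(R)}{V(r)}+8d(s)\frac{r^2}{R^2}\,d(a).
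\end{equation}

Let $\beta=(D+2)\log4$, and fix $k\geq1$ with $8d(s)4^{-2k}\leq\frac12e^{-3\beta}$. These constants do not depend on $f$. The function $\ell$ is non-decreasing and $\ell(n)\leq(D+2)\log{n}+O(1)$. So the non-negative numbers
\[
\bigl(\ell(4^{j+1})-\ell(4^j)\bigr)+\tfrac1k\bigl(\log{V(4^j)}-\log{V(4^{j-k})}\bigr)
\]
have Ces\`aro means with upper limit at most $2\beta$. Choose a large $j$ for which this number is at most $3\beta$, and take $R=4^j$ and $r=4^{j-k}$. Then \eqref{key} gives $\frac12e^{-3\beta}d(a)\leq2e^{3k\beta}$.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{exist}
The space $\cH(s\bar{s})$ contains a non-constant function.
\end{proposition}

\begin{proof}
Let $P$ be the self-adjoint Markov operator with kernel $p$ on $\ell^2(I,m)$. For a scalar function $\varphi$ we have $\|\nabla_s\varphi\|_\infty^2=2\langle(1-P)\varphi,\varphi\rangle$, where the subscript $\infty$ means summation over all of $I$. Since $\liminf{V(n+1)/V(n)}=1$, indicator functions of balls show that $1$ is in the spectrum of $P$. It is not an eigenvalue, because the chain is irreducible and $m(I)=\infty$. Given $\eps>0$, we can therefore approximate a vector in the spectral subspace of $[1-\eps^2,1)$ and obtain a real, finitely supported $\varphi$ with
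\[
\|\nabla_s\varphi\|_\infty=1,\qquad\|P\varphi-\varphi\|_\infty\leq\eps.
\]

For $y\in{I}$ let $\xi_y=(1_y\tens\bar{R}_s^*)\bigl((\nabla_s\varphi)_y\tens1_{\bar{s}}\bigr)\colon{ys\bar{s}}\to{y}$. Then $\sum_yd(y)^2\|\xi_y\|^2=d(s)$. Define $g\in\cF(s\bar{s})$ by
\[
g_x=\sum_{y\in{I}}d(y)^2(\tr_y\tens\id)\bigl((\nabla_x\varphi)_y(\xi_y\tens1_x)\bigr).
\]
For $x\in{I}$ the Cauchy--Schwarz inequality and Lemma \ref{poinc} give
\[
|g|(x)\leq{d(s)^{1/2}}\|\nabla_x\varphi\|_\infty\leq{d(s)}|x|.
\]
With $\psi=P\varphi-\varphi$ we have
\[
(\id\tens\tr_s)(g_{xs})-g_x=\sum_{y\in{I}}d(y)^2(\tr_y\tens\id)\bigl(\psi_{yx}(\xi_y\tens1_x)\bigr).
\]
As $m$ is stationary for $p_x$, the norm $\|\cdot\|_2$ of this morphism is at most $d(s)^{1/2}\eps$. Finally $g_\I=0$. The conjugate equations give $(\xi_y\tens1_s)(1_{ys}\tens{R_s})=(\nabla_s\varphi)_y$, whence
\[
\tr_s\bigl(g_s(1_s\tens{R_s})\bigr)=\|\nabla_s\varphi\|_\infty^2=1.
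\]

Now let $\eps\to0$ and pass to a pointwise convergent subsequence. The limit is harmonic and has linear growth. It vanishes at $\I$ but not at $s$.
\end{proof}

\section{Extensions in the center and compact Lie groups}\label{Lie}

\subsection{A non-split extension}

\begin{proposition}\label{ext}
There is a non-split exact sequence
\begin{equation}\label{seq}
0\longrightarrow\I\overset{\iota}{\longrightarrow}E\overset{q}{\longrightarrow}Y\longrightarrow0
\end{equation}
in $\cZ(\cC)$ in which $Y$ is simple and unitary.
\end{proposition}

\begin{proof}
\emph{Step 1: the half-braiding.} Let $H$ and $h$ be as in Proposition \ref{findim}. For $t\in\cC$ the left translate $x\mapsto(R_t^*\tens1_x)(1_{\bar{t}}\tens{h_{tx}})$ belongs to $\cH(\bar{t}Ht)$. By Proposition \ref{findim} and Frobenius reciprocity there is a unique $c_t\colon{Ht}\to{tH}$ such that
\begin{equation}\label{transl}
h_{tx}=(1_t\tens{h_x})(c_t\tens1_x),\qquad{x}\in\cC.
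\end{equation}
Uniqueness shows that $c$ is natural and multiplicative, so $(H,c)\in\cZ(\cC)$. The constant function $1$ equals $h\iota$ for a central monomorphism $\iota\colon\I\to{H}$. By Proposition \ref{exist}, $\iota$ is not onto. Let $E$ be a minimal central subobject of $H$ strictly containing $\iota(\I)$, and let $Y=E/\iota(\I)$. Then $Y$ is simple.

\emph{Step 2: unitarity.} Fix $n$ and $\delta>0$ with $Q_n(h)\geq\delta$. By \eqref{transl},
\[
\delta\,c_t^*c_t\leq{c_t^*}\bigl(1_t\tens{Q_n(h)}\bigr)c_t=\sum_{x\in{B_n}}d(x)^2(\id\tens\tr_x)(h_{tx}^*h_{tx}).
\]
Since $h$ has linear growth, $\tr(c_{s^k}^*c_{s^k})=O(k^2)$. The half-braiding of $Y$ is a compression of that of $H$, so it obeys the same bound. From now on $c$ denotes the half-braiding of $Y$.

Consider the positive map
\[
\Phi(Q)=(\id\tens\tr_s)\bigl(c_s^*(1_s\tens{Q})c_s\bigr)
\]
on $\End(Y)$. We have $\Phi^k(1)=(\id\tens\tr_{s^k})(c_{s^k}^*c_{s^k})$, so its spectral radius $\rho$ is at most $1$. By the Perron--Frobenius theorem there is a non-zero $Q\geq0$ with $\Phi(Q)=\rho{Q}$. The kernel $Y'$ of $Q$ satisfies $c_s(Y's)\subset{sY'}$. Hence it is a central subobject, and so it is zero.

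After conjugating $c$ by $Q^{1/2}$ we may assume that $\Phi(1)=\rho$. Then $T=c_s^*c_s$ satisfies $\tr{T}=\rho$. Frobenius reciprocity is isometric for $\Tr$, it carries $c_{\bar{s}}$ to $c_s^{-1}$, and $\bar{s}\cong{s}$. So $\tr{T^{-1}}=\rho$ as well. Thus $\tr(T+T^{-1})\leq2$, which forces $T=1$. As $s$ generates $\cC$, the half-braiding is unitary.

\emph{Step 3: the sequence does not split.} Let $j\colon{Y}\to{H}$ be central and put $g=hj$. By \eqref{transl} we have $g_{tx}=(1_t\tens{g_x})(c_t\tens1_x)$, now with $c$ unitary. In particular $|g|(s)=|g|(\I)$, so \eqref{pyth} gives $g_s=g_\I\tens1_s$. It follows that $g_{ts}=g_t\tens1_s$ for all $t$, so $g$ is constant. Since $h$ is injective, $j=\iota\,g_\I$. Hence $j$ is not a section of $q$.
\end{proof}

\subsection{Symmetry of the braiding}

Consider any sequence \eqref{seq} with the properties stated in Proposition \ref{ext}. Split it in $\cC$, so that $E=\I\oplus{Y}$. The half-braiding of $E$ then has the form
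\[
c_{E,x}=\begin{pmatrix}1_x&f_x\\0&c_{Y,x}\end{pmatrix}
\]
with $f\in\cF(Y)$. Multiplicativity amounts to the Leibniz rule
\begin{equation}\label{leib}
f_{xy}=f_x\tens1_y+(1_x\tens{f_y})(c_{Y,x}\tens1_y).
\end{equation}
The function $f$ is injective. Indeed, by \eqref{leib} the largest subobject of $Y$ on which $f$ vanishes is central, and it is not $Y$ because the sequence does not split.

\begin{proposition}\label{symm}
For every unitary $W\in\cZ(\cC)$ we have $c_{W,Y}c_{Y,W}=1$, and the morphism $f_W\colon{YW}\to{W}$ is central. Moreover $\theta_Y=1$.
\end{proposition}

\begin{proof}
The only central subobjects of $E$ are $0$, $\iota(\I)$ and $E$, and $E$ is not semisimple. So every central morphism from a unitary object to $E$ factors through $\iota$.

The central endomorphism $c_{W,E}c_{E,W}-1$ of $EW$ has the matrix
\[
\begin{pmatrix}0&f_W\\0&c_{W,Y}c_{Y,W}-1\end{pmatrix}.
\]
It therefore equals $S(q\tens1)$ for a central morphism $S\colon{YW}\to{EW}$. By Frobenius reciprocity $S$ corresponds to a central morphism $YW\overline{W}\to{E}$, whose source is unitary. This morphism factors through $\iota$, so $S$ factors through $\iota\tens1_W$. Hence the lower right entry of the matrix is zero, and $S=(\iota\tens1)f_W$. In particular $f_W$ is central.

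Similarly $\theta_E-1$ vanishes on $\iota(\I)$, so it defines a central morphism $Y\to{E}$. This factors through $\iota$, which means that $\theta_Y=1$.
\end{proof}

By Proposition \ref{symm} the unitary objects of $\cZ(\cC)$ generated by $Y$ form a symmetric category $\langle{Y}\rangle$ with trivial twist. For $W,W'\in\langle{Y}\rangle$ the morphism $c_{W,W'}=c_{W',W}^{-1}$ is natural in \emph{both} variables for all morphisms of $\cC$. So the subcategory $\cK\subset\cC$ generated by $Y$ is symmetric with trivial twist as well.

The Doplicher--Roberts theorem gives a symmetric fiber functor on $\cK$. Taking its automorphisms on $\cK$ and on $\langle{Y}\rangle$ we obtain compact groups $L\subset{K}$ with
\[
\langle{Y}\rangle=\Rep{K},\qquad\cK=\Rep{L}.
\]
The forgetful functor is restriction from $K$ to $L$, and $c_{W,x}$ is the flip for $W\in\Rep{K}$ and $x\in\Rep{L}$. The object $Y$ is a faithful irreducible representation of $K$. In particular $K$ and $L$ are Lie groups.

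\begin{lemma}\label{conn}
After replacing $\cC$ by a Morita equivalent category we may assume that $L$ is connected. If $\cC$ has no non-trivial finite subcategory, then $L$ is already connected.
\end{lemma}

\begin{proof}
The second claim holds because $\Rep(L/L^\circ)$ is a finite subcategory of $\cC$.

For the first claim take the connected Q-system $A=\C(L/L^\circ)\in\cK$, and transport \eqref{seq} to $\cZ({}_A\cC_A)$ by the equivalence of Section \ref{subsCen}. The algebra $A$ is commutative and the half-braidings with $A$ are flips. So for $W,W'\in\Rep{K}$ the bimodule maps $W\tens{A}\to{W'\tens{A}}$ are the equivariant maps of the corresponding vector bundles over $L/L^\circ$. These form the space $\Hom_{L^\circ}(W,W')$. Thus $L$ gets replaced by $L^\circ$.
\end{proof}

\subsection{A dichotomy}

\begin{theorem}\label{dich}
Let $\cC$ be an infinite finitely generated category of polynomial growth. Then $\cC$ is Morita equivalent to a category $\cC'$ with one of the following properties:
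\begin{enumerate}
\item\label{dich1} $\cC'$ is graded by an infinite group;
\item\label{dich2} there are subcategories $\cC'\supset\cC_1\supset\cC_2$, each the neutral component of a grading of the previous one by a finite group, such that $\cC_2\simeq\Rep{L}\boxtimes\cD$ for a category $\cD$ and a non-trivial compact connected Lie group $L$ with trivial center.
\end{enumerate}
If $\cC$ has no non-trivial finite subcategory, one can take $\cC'=\cC$.
\end{theorem}

\begin{proof}
By Lemma \ref{conn} we may assume that $L$ is connected. We begin with a general remark. Let $W\in\cZ(\cC)$ be isomorphic in $\cC$ to a multiple of $\I$. For $x\in{I}$ the morphism $c_{W,x}$ is then an invertible scalar matrix $\pi(x)$, and $\pi(z)=\pi(y)\pi(x)$ whenever $z\prec{xy}$. So $x\mapsto\pi(x)^{-1}$ is a grading by a group of matrices.

If $L$ is trivial, the remark applies to $E$. The resulting group is infinite, since otherwise Maschke's theorem would split \eqref{seq}. This is case \eqref{dich1}. Assume from now on that $L$ is non-trivial.

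\emph{Step 1: $Y$ is the complexified Lie algebra of $L$.} Let $\eta\in{Y}$. The operators $f_W(\eta\tens\cdot\,)$ for $W\in\Rep{L}$ are natural in $W$, and by \eqref{leib} they act on tensor products as a derivation. By Tannaka duality they come from an element $\partial\eta\in\fl_\CC$. By Proposition \ref{symm} the linear map $\partial\colon{Y}\to\fl_\CC\subset\fk_\CC$ is $K$-equivariant.

For $T\colon{Wx}\to{y}$ with $W\in\Rep{L}$, naturality gives $f_y(1_Y\tens{T})=Tf_{Wx}$. We expand $f_{Wx}$ by \eqref{leib}. In the notation of Section \ref{subsRep} the result is
\begin{equation}\label{comm}
f_y(\eta)\,\tau-\tau\,f_x(\eta)=\partial\eta\cdot\tau,\qquad\eta\in{Y},\ \tau\in[x,y].
\end{equation}
Let $x\in{I}$. By \eqref{matrix} the action of $\fl_\CC$ on $[x,x]$ is implemented by a unique traceless representation $\dot\sigma_x$. By \eqref{comm} the difference $f_x(\eta)-\dot\sigma_x(\partial\eta)$ is a scalar, and it is an $L$-invariant linear functional of $\eta$. Hence
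\begin{equation}\label{fsigma}
f_x(\eta)=\dot\sigma_x(\partial\eta)
\end{equation}
for $\eta$ in the orthogonal complement of $Y^L$. This complement is non-zero because $L$ acts faithfully on $Y$. Since $f$ is injective, $\partial\neq0$.

As $Y$ is irreducible, $\partial$ identifies it with a $K$-invariant ideal of $\fk_\CC$ which is contained in $\fl_\CC$ and on which $K$ acts faithfully. The Lie algebra $\fk_\CC$ is reductive, and both its center and a complementary ideal act trivially on this ideal. So both are zero. Therefore $Y=\fl_\CC=\fk_\CC$ is semisimple, and $L=K^\circ$ has trivial center. In particular $Y^L=0$, and \eqref{fsigma} holds for all $\eta$.

\emph{Step 2: making $\cK$ central.} The group $L$ is normal of finite index in $K$, so $A=\C(K/L)\in\Rep{K}$ is a multiple of $\I$ in $\cC$. Its multiplication is a central morphism, so the matrices $\pi(x)$ are automorphisms of the algebra $\C(K/L)$. We obtain a grading by a finite group. Its neutral component $\cC_1$ contains $\cK$, and $A$ is a multiple of $\I$ in $\cZ(\cC_1)$.

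Let $W,W'\in\Rep{K}$. An $L$-morphism $T\colon{W}\to{W'}$ is the composition of $\delta_L\tens1\colon{W}\to{AW}$ with the $K$-morphism $\delta_{kL}\tens{w}\mapsto{kTk^{-1}w}$. Both factors are morphisms in $\cZ(\cC_1)$. Hence the half-braidings descend to all objects of $\cK$. We get unitaries $c_{W,x}$ for $W\in\cK$ and $x\in\cC_1$ which are natural and multiplicative in both variables.

\emph{Step 3: a second finite grading.} By \eqref{fsigma}, for every $x$ the map $f_x\colon\fl_\CC\to[x,x]$ is a representation. It integrates to a representation $\sigma_x$ of $\widetilde{L}$. For $x\in{I}$ let $\chi(x)$ be the character by which the finite group $Z(\widetilde{L})$ acts in $\sigma_x$.

Let $x,y\in\cC_1$ be irreducible. The formulas $S\mapsto{S\tens1_y}$ and $T\mapsto(1_x\tens{T})(c_{W,x}\tens1_y)$ define unital homomorphisms from $[x,x]$ and $[y,y]$ to $[xy,xy]$. Their ranges commute, because $c$ is natural and equals the flip on $\cK$. By \eqref{leib}, $\sigma_{xy}$ is the product of the images of $\sigma_x$ and $\sigma_y$. So $Z(\widetilde{L})$ acts in $\sigma_{xy}$ by the scalar character $\chi(x)\chi(y)$. Thus $\chi$ is a grading of $\cC_1$ by a finite group. Let $\cC_2$ be its neutral component.

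\emph{Step 4: splitting.} Let $\cD$ consist of the $x\in\cC_1$ with $f_x=0$, that is, those for which $c_{E,x}$ is block diagonal. This condition is stable under tensor products, conjugates and subobjects, so $\cD$ is a subcategory. The unitaries $c_{W,x}$ make $W\boxtimes{x}\mapsto{Wx}$ a unitary tensor functor $\cK\boxtimes\cD\to\cC_1$.

For $x,y\in\cD$ formula \eqref{comm} shows that $L$ acts trivially on $[x,y]$. Hence
\[
\Hom(Wx,W'y)=\Hom_L\bigl(\overline{W'}W,[x,y]\bigr)=\Hom_L(W,W')\tens\Hom(x,y),
\]
and the functor is fully faithful. Its range lies in $\cC_2$. Conversely, let $x\in\cC_2$ be irreducible. Then $\sigma_x\in\Rep{L}$. By Section \ref{subsRep} we have $x\cong\sigma_xx_0$ for an irreducible $x_0$ with $\sigma_{x_0}$ trivial, and such an $x_0$ lies in $\cD$. So $\cC_2\simeq\Rep{L}\boxtimes\cD$.
\end{proof}

\section{Gradings}\label{Grad}

\subsection{Neutral components}

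Part \eqref{ker3} of the next lemma adapts an argument of Milnor \cite{Mi}.

\begin{lemma}\label{kernel}
Let $\cC$ be a finitely generated category with $V(n)=O(n^D)$, graded by a group $\Gamma$.
\begin{enumerate}
\item\label{ker1} The group $\Gamma$ is finitely generated and virtually nilpotent.
\item\label{ker2} If $\Gamma$ is finite, then $\cC_e$ is finitely generated.
\item\label{ker3} If $\Gamma=\ZZ$, then the neutral component is finitely generated and has growth $O(n^{D-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Ad \eqref{ker1}. The degrees of the components of $s$ generate $\Gamma$, and the ball of radius $n$ has at most $V(n)$ elements. Now apply \cite{Gr}.

Ad \eqref{ker2}. For any $\Gamma$ choose non-zero objects $x_\gamma\in\cC_\gamma$ with $x_e=\I$. Inserting $\I\prec\bar{x}_\gamma{x_\gamma}$ between the letters of a word, we see that $\cC_e$ is generated by the objects
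\begin{equation}\label{schreier}
x_\gamma\,u\,\bar{x}_{\gamma\deg{u}},\qquad\gamma\in\Gamma,\ u\in{B_1}.
\end{equation}
For finite $\Gamma$ there are finitely many of them.

Ad \eqref{ker3}. Let $t\in{I}$ have degree $1$, and take $x_k=t^k$ and $x_{-k}=\bar{t}^{\,k}$ for $k\geq0$. Let $w$ be a self-conjugate object of degree $0$ which contains $t\bar{t}$, $\bar{t}t$ and the objects \eqref{schreier} with $|\gamma|\leq\max_{u\in{B_1}}|\deg{u}|$. Then the neutral component is generated by the objects $t^jw\bar{t}^{\,j}$ and $\bar{t}^{\,j}wt^j$ with $j\geq0$.

Let $\cB_k$ be generated by the $t^jw\bar{t}^{\,j}$ with $0\leq{j}\leq{k}$. We have $tab\bar{t}\prec(ta\bar{t})(tb\bar{t})$. So if $\cB_{k+1}=\cB_k$, then $t\cB_k\bar{t}\subset\cB_k$ and the chain is constant from then on.

Suppose that this never happens. For $k\geq1$ choose an irreducible $v_k\prec{t^kw\bar{t}^{\,k}}$ outside $\cB_{k-1}$. Put $S_0=\{\I\}$ and $S_k=S_{k-1}\cup{S_{k-1}v_k}$. The union is disjoint, because $S_{k-1}\subset\cB_{k-1}$ and $v_k\notin\cB_{k-1}$. By \eqref{meas} we get $m(S_k)\geq2^k$, while $S_k\subset{B_{Ck^2}}$ for a constant $C$. This contradicts polynomial growth. The same argument applies with $\bar{t}$ in place of $t$, and finite generation follows.

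Finally let $S$ be the ball of radius $n$ in the neutral component. The sets $St^j$ with $0\leq{j}<n$ are disjoint and lie in $B_{Cn}$ for a constant $C$. So $n\,m(S)\leq{V(Cn)}$.
\end{proof}

\subsection{Categories of nilpotent type}

\begin{definition}\label{niltype}
A finitely generated category is \emph{of nilpotent type} if it has a grading by a virtually nilpotent group whose neutral component contains a subcategory $\Rep{K}$ of finite index. Here $K$ is a compact connected Lie group with trivial center, possibly the trivial group.
\end{definition}

Such a group $K$ is semisimple. We shall use the following property of it. For any finite set of irreducible representations $W$ of $K$ there is an irreducible $U$ with $W\prec\overline{U}U$ for all of them. Indeed, if the highest weight of $U$ is far enough from the walls, the multiplicity of $U$ in $UW$ is the dimension of the zero weight space of $W$ \cite{PRV}. This dimension is positive because the center of $K$ is trivial.

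\begin{proposition}\label{extension}
Let $\cC$ be a finitely generated graded category of polynomial growth. If its neutral component is of nilpotent type, then so is $\cC$.
\end{proposition}

\begin{proof}
Denote the neutral component by $\cB$. Let $\cB$ be graded by $\Lambda_0$ as in Definition \ref{niltype}, with neutral component $\cT\supset\cK=\Rep{K}$. The group $\Lambda_0$ is virtually torsion free, so it has a largest finite normal subgroup. Dividing by this subgroup enlarges $\cT$ by a finite index. We may thus assume that $\Lambda_0$ has no non-trivial finite normal subgroup.

For $b\in\cB$ let $\Delta(b)\subset\Lambda_0$ be the finite set of degrees of its components. Fix a homogeneous component $\cC_\gamma$ of $\cC$. We claim that for $u,w\in\cC_\gamma$ and irreducible $x\in\cC_\gamma$
\begin{equation}\label{groupoid}
\Delta(\bar{u}x)\,\Delta(\bar{x}w)=\Delta(\bar{u}w).
\end{equation}
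We may assume that $u$ and $w$ are irreducible. The inclusion $\supset$ follows from $\I\prec{x\bar{x}}$. Conversely, let $b\prec\bar{u}x$ and $b'\prec\bar{x}w$ be irreducible. Then $w\prec{xb'}\prec{ubb'}$, so $\bar{u}w$ shares a component with the homogeneous object $bb'$. This proves \eqref{groupoid}.

Now consider
\[
S_x=\bigcup_{t\in\cT}\Delta(\bar{x}tx).
\]
We show that it is a finite normal subgroup of $\Lambda_0$.

The set $S_x$ does not depend on the irreducible $x\in\cC_\gamma$. Indeed, any other irreducible $y\in\cC_\gamma$ satisfies $y\prec{bx}$ for an irreducible $b\in\cB$. Then $\bar{y}ty\prec\bar{x}(\bar{b}tb)x$, and $\bar{b}tb\in\cT$. Write $S=S_x$.

By \eqref{groupoid} we have $\Delta(\bar{x}tx)\Delta(\bar{x}t'x)=\Delta(\bar{x}tt'x)$, so $S$ is closed under multiplication. Every $\lambda\in\Lambda_0$ lies in $\Delta(\bar{x}y)$ for some irreducible $y\in\cC_\gamma$. Using \eqref{groupoid} twice we get $\lambda^{-1}\Delta(\bar{x}tx)\lambda\subset\Delta(\bar{y}ty)$. So $S$ is invariant under conjugation.

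It remains to see that $S$ is finite. Let $k=|\Delta(\bar{x}x)|$. By \eqref{groupoid}, $|\Delta(\bar{y}y')|\leq{k}$ for all irreducible $y,y'\in\cC_\gamma$. Choose $z\in\cT$ such that every irreducible $t\in\cT$ satisfies $t\prec{Wz}$ for some $W\in\cK$, and put $x'=x\oplus{zx}$. For a finite set of irreducible objects $t\in\cT$ we can find an irreducible $U\in\cK$ such that
\[
\bar{x}tx\prec\overline{(Ux')}\,(Ux')
\]
for all of them. An irreducible $v$ occurs in $\overline{U}U$ at most $d(v)$ times. So the number of components of $Ux'$ is at most
\[
\dim\End(Ux')=\dim\Hom(\overline{U}U,x'\overline{x'})\leq{d(x')^2}.
\]
This bound does not depend on $U$. Hence $|S|\leq{k\,d(x')^4}$.

We conclude that $S$ is trivial. Since $\gamma$ was arbitrary, $\bar{x}\cT{x}\subset\cT$ for all $x\in{I}$. It follows that ``$\bar{x}y\in\cT$'' is an equivalence relation on $I$, and that the class of a component of $xy$ depends only on the classes of $x$ and $y$. So the classes form a group which grades $\cC$, with neutral component $\cT$. This group is virtually nilpotent by Lemma \ref{kernel}\eqref{ker1}.
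\end{proof}

For a group $N$ and $\omega\in{H^3(N,\TT)}$ let $\Hilb_N^\omega$ be the category of finite dimensional $N$-graded Hilbert spaces with associator $\omega$. Every category whose irreducible objects are all invertible has this form.

\begin{proposition}\label{product}
A category of nilpotent type contains a subcategory of finite index equivalent to $\Rep{K}\boxtimes\Hilb_N^\omega$. Here $K$ is as in Definition \ref{niltype} and $N$ is finitely generated, torsion free and nilpotent.
\end{proposition}

\begin{proof}
Let $\cC$ be graded by $\Lambda$, with neutral component $\cT\supset\cK=\Rep{K}$. Choose $z\in\cT$ such that every irreducible $t\in\cT$ satisfies $t\prec{Wz}$ for an irreducible $W\in\cK$. For such $t$ and $W$ we have $W\prec{t\bar{z}}$. Since $K$ has finitely many irreducible representations of bounded dimension, $\cT$ has only finitely many objects of bounded dimension. Also $d(t)\leq{d(z)}\dim{W}\leq{d(z)}\dim[z,t]$, so by additivity
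\begin{equation}\label{pp}
d(t)\leq{d(z)}\dim[z,t],\qquad{t}\in\cT.
\end{equation}

\emph{Step 1: each $\cC_\lambda$ has an irreducible object of bounded dimension.} Let $y,y'\in{I}$ generate the same $\cK$-module category. By Section \ref{subsRep},
\[
(\sigma_y\tens\bar\sigma_y)\,y'\cong(\sigma_{y'}\tens\bar\sigma_y)\,y.
\]
Hence $d(y')/d(y)=\dim\sigma_{y'}/\dim\sigma_y$, and $\dim[y',y]=(\dim\sigma_y)^2d(y')/d(y)$. For all other irreducible $y'$ we have $[y',y]=0$. Applying \eqref{pp} to $y\bar{y}\in\cT$ we get
\[
d(y)^2\leq{d(z)}\dim[zy,y]\leq{d(z)^2}(\dim\sigma_y)^2.
\]
The group $Z(\widetilde{K})$ has finitely many characters. So each $\cK$-module category generated by an irreducible object contains an irreducible $y$ with $\dim\sigma_y$ below a fixed bound. We can therefore choose irreducible $y_\lambda\in\cC_\lambda$ with $\sup_\lambda{d(y_\lambda)}<\infty$.

\emph{Step 2: invertible objects.} The separable algebras $y_\lambda\bar{y}_\lambda\in\cT$ have finitely many underlying objects. A given object $b$ carries only finitely many separable algebra structures up to isomorphism (cf.~\cite{IK}). Indeed, the second Hochschild cohomology of a separable algebra vanishes. So its orbit under $\operatorname{Aut}(b)$ is open in the affine variety of associative products on $b$, and there are only finitely many open orbits.

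Suppose that $y_\lambda\bar{y}_\lambda\cong{y_\mu\bar{y}_\mu}$ as algebras. Then $y_\mu$ is a left $y_\lambda\bar{y}_\lambda$-module. Every such module has the form $y_\lambda{g}$ with $g\in\cC$. Comparing dimensions we find $d(g)=1$, so $g$ is invertible, of degree $\lambda^{-1}\mu$.

Let $G$ be the group of classes of invertible objects of $\cC$. We have shown that its image in $\Lambda$ has finite index. The kernel of $G\to\Lambda$ consists of objects of $\cT$ of dimension $1$, so it is finite. Hence $G$ is finitely generated and virtually nilpotent.

\emph{Step 3: commutation.} The group $G$ acts on $\cT$ by conjugation and preserves dimensions. So the irreducible objects of $\cT$ have finite orbits. As $\cK$ is finitely generated, a subgroup of finite index preserves $\cK$.

By \cite{NT}, the group of isomorphism classes of autoequivalences of $\Rep{K}$ is $H^2(\hh{Z(K)},\TT)\rtimes\operatorname{Out}(K)$ for every compact connected group $K$. In our case this group is finite. So we can choose a torsion free nilpotent subgroup $N\subset{G}$ of finite index whose elements act on $\cK$ by functors monoidally isomorphic to the identity.

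This gives unitaries $gW\to{Wg}$ for $g\in{N}$, natural and multiplicative in $W\in\cK$. They are unique, because the monoidal automorphisms of the identity functor of $\Rep{K}$ form the trivial group $Z(K)$. By uniqueness they are also multiplicative in $g$. Let $\Hilb_N^\omega$ be the subcategory generated by $N$. Then $W\boxtimes{g}\mapsto{Wg}$ is a unitary tensor functor $\cK\boxtimes\Hilb_N^\omega\to\cC$. It is fully faithful because $N$ embeds in $\Lambda$.

Finally let $\lambda_1,\dots,\lambda_k$ represent the right cosets of $N$ in $\Lambda$. Every irreducible object of $\cC$ is contained in $gWzy_{\lambda_i}$ for some $g\in{N}$, $W\in\cK$ and $i$. So the index is finite.
\end{proof}

\section{Polynomial growth and quantum subgroups}\label{cons}

For a finitely generated nilpotent group $N$ with lower central series $(N_i)_{i\geq1}$ put
\[
\gr{N}=\sum_ii\operatorname{rank}(N_i/N_{i+1}).
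\]
The group $N$ grows like $n^{\gr{N}}$ \cite{Ba}. For a compact connected Lie group $K$ the category $\Rep{K}$ grows like $n^{\dim{K}}$ \cite{BV,DPR}.

\begin{theorem}\label{main}
For a finitely generated rigid \cst-tensor category $\cC$ the following are equivalent:
\begin{enumerate}
\item\label{main1} $\cC$ has polynomial growth;
\item\label{main2} $\cC$ is Morita equivalent to a category of nilpotent type;
\item\label{main3} $\cC$ is Morita equivalent to a category which contains $\Rep{K}\boxtimes\Hilb_N^\omega$ with finite index, where $K$ is a compact connected Lie group with trivial center, $N$ is a finitely generated torsion free nilpotent group and $\omega\in{H^3(N,\TT)}$.
\end{enumerate}
In this case $V(n)$ is bounded above and below by positive multiples of $n^{\dim{K}+\gr{N}}$. If $\cC$ has no non-trivial finite subcategory, the categories in \eqref{main2} and \eqref{main3} can be taken to be $\cC$ itself.
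\end{theorem}

\begin{proof}
\eqref{main1} $\Rightarrow$ \eqref{main2}. We use induction on the integer $D\geq0$ for which $V(n)=O(n^D)$. A finite category is of nilpotent type, and this covers $D=0$. Let $\cC$ be infinite. By Theorem \ref{dich} and Lemma \ref{sameGrowth} we may assume that $\cC$ itself has one of the two properties listed in that theorem.

Suppose that $\cC$ is graded by an infinite group $\Gamma$. By Lemma \ref{kernel}\eqref{ker1}, $\Gamma$ has a normal subgroup of finite index which maps onto $\ZZ$. We obtain subcategories $\cC\supset\cC_1\supset\cC_2$, where $\cC_1$ is the neutral component of a finite grading of $\cC$ and $\cC_2$ is the neutral component of a $\ZZ$-grading of $\cC_1$. By Lemma \ref{kernel} both are finitely generated, and $\cC_2$ has growth $O(n^{D-1})$. By induction there is a connected Q-system $A\in\cC_2$ such that ${}_A(\cC_2)_A$ is of nilpotent type.

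Suppose instead that $\cC\supset\cC_1\supset\cC_2\simeq\Rep{L}\boxtimes\cD$ as in Theorem \ref{dich}\eqref{dich2}. By Lemma \ref{kernel}\eqref{ker2} the categories $\cC_1$ and $\cC_2$ are finitely generated, and hence so is $\cD$. The growth function of a product is the product of the growth functions, and $L$ is infinite. So $\cD$ has growth $O(n^{D-1})$. By induction there is a connected Q-system $A\in\cD$ such that ${}_A\cD_A$ is of nilpotent type. Then ${}_A(\cC_2)_A\simeq\Rep{L}\boxtimes{}_A\cD_A$ is of nilpotent type too.

In both cases each category in the chain
\[
{}_A\cC_A\supset{}_A(\cC_1)_A\supset{}_A(\cC_2)_A
\]
is the neutral component of a grading of the previous one. All three are finitely generated and have polynomial growth by Lemma \ref{sameGrowth}. Applying Proposition \ref{extension} twice, we find that ${}_A\cC_A$ is of nilpotent type.

If $\cC$ has no non-trivial finite subcategory, then neither do its subcategories. By the last sentence of Theorem \ref{dich} the whole induction then takes place inside $\cC$, with $A=\I$.

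\eqref{main2} $\Rightarrow$ \eqref{main3}. This is Proposition \ref{product}.

\eqref{main3} $\Rightarrow$ \eqref{main1}. The category $\Rep{K}\boxtimes\Hilb_N^\omega$ grows like $n^{\dim{K}+\gr{N}}$. By Lemma \ref{sameGrowth} so does $\cC$.
\end{proof}

\begin{corollary}\label{GK}
Let $\GG$ be a compact matrix quantum group of Kac type. Then the Gelfand--Kirillov dimension of $\Pol(\GG)$ is an integer or infinite. It is finite if and only if $\Rep\GG$ satisfies condition \eqref{main3} of Theorem \ref{main}.
\end{corollary}

The next statement has exactly the form of Gromov's theorem. We write $\hh{N}$ for the compact quantum group dual to a discrete group $N$.

\begin{corollary}\label{subgroup}
Let $\GG$ be a compact matrix quantum group such that $\hh{\GG}$ has no non-trivial finite quantum subgroup. Then $\hh{\GG}$ has polynomial growth if and only if it has an open quantum subgroup $\hh{\LL}$ of finite index such that $\LL$ is a twist of $K\times\hh{N}$ by a unitary dual $2$-cocycle, with $K$ and $N$ as in Theorem \ref{main}.
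\end{corollary}

\begin{proof}
Sufficiency follows from Lemma \ref{sameGrowth}, since twisting does not change the representation category.

Conversely, by Theorem \ref{main} the category $\Rep\GG$ itself contains $\Rep{K}\boxtimes\Hilb_N^\omega$ with finite index. This subcategory is $\Rep\LL$ for an open quantum subgroup $\hh{\LL}$ of $\hh{\GG}$. The class $\omega$ is trivial because $\Hilb_N^\omega$ inherits a fiber functor. So $\LL$ is defined by a unitary fiber functor on $\Rep(K\times\hh{N})$. This functor preserves dimensions because $\GG$ is of Kac type. Hence it comes from a unitary dual $2$-cocycle \cite[Chapter 3]{NTbook}.
\end{proof}

\begin{remark}
In the situation of Corollary \ref{subgroup}, the grading from Theorem \ref{main}\eqref{main2} is a homomorphism $\Pi$ from $\hh{\GG}$ onto a virtually nilpotent group $\Lambda$. By \eqref{meas} all homogeneous components have the same Haar measure. So the action associated with $\Pi$ is integrable exactly when the neutral component is finite, in agreement with \cite[Theorem 6.1]{KKS}. Under our hypothesis this happens only when $K$ is trivial and $\hh{\GG}=\Lambda$. Thus $K$ measures the failure of integrability of $\Pi$.
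\end{remark}

We end with two recognition results.

\begin{corollary}\label{simple}
\noindent
\begin{enumerate}
\item\label{simple1} Let $\cC$ be an infinite category of polynomial growth which has no non-trivial proper subcategory. Then $\cC\simeq\Rep{K}$ for a compact connected simple Lie group $K$ with trivial center.
\item\label{simple2} Let $G$ be a compact connected Lie group with trivial center. Every rigid \cst-tensor category with the same fusion rules and dimensions as $\Rep{G}$ is equivalent to $\Rep{G}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Ad \eqref{simple1}. The category is generated by any non-trivial irreducible object, and it has no non-trivial finite subcategory. By Theorem \ref{main} it equals $\Rep{K}\boxtimes\Hilb_N^\omega$. A non-trivial torsion free group has non-trivial proper subgroups, so $N$ is trivial. For the same reason $K$ has no non-trivial proper closed normal subgroup.

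Ad \eqref{simple2}. Let $\cC$ be such a category. Subcategories and finiteness of the index can be read off from the fusion rules. Since $G$ has no non-trivial finite quotient, $\cC$ has no non-trivial finite subcategory. Since $G$ has no non-trivial finite normal subgroup, $\cC$ has no proper subcategory of finite index. Since $G$ is semisimple, $\cC$ has no non-trivial invertible object. Theorem \ref{main} therefore gives $\cC\simeq\Rep{K}$. A compact connected group is determined by its fusion rules \cite{Mc}, so $K\cong{G}$.
\end{proof}

\section{Appendix}\label{appendix}

\subsection{Classical case}

Let us see what the construction gives for groups and their duals. If $\cC=\Hilb_\Gamma$, then $\cH(a)=0$ for irreducible $a\neq\I$, and $\cH(\I)$ is the space of ordinary harmonic functions of linear growth on $\Gamma$. Proposition \ref{findim} is then the linear growth case of Kleiner's theorem. The group $L$ is trivial, and the grading in Theorem \ref{dich} is a homomorphism from $\Gamma$ to a group of affine isometries.

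If $\cC=\Rep{G}$ for a compact connected semisimple Lie group $G$, then the derived representations $f_x\colon\mathfrak{g}_\CC\tens{x}\to{x}$ form a harmonic function of linear growth which is not scalar. This is why functions with values in arbitrary objects are needed in Section \ref{Harm}.

The Morita equivalence in Theorem \ref{main} cannot be omitted in general. Every infinite subcategory of $\Rep{O(2)}$ is again equivalent to $\Rep{O(2)}$, which is not a product of the required form. On the other hand $\Rep{O(2)}$ is Morita equivalent to $\Hilb_{\ZZ\rtimes\ZZ/2}$.

\subsection{Invariance of the Haar measure}

The following formula is the categorical form of invariance of the Haar weight of a discrete quantum group. It is well known, and we include a proof for completeness.

\begin{lemma}\label{slide}
Let $u\in\cC$, and let $G_y\in\End(uy)$ be a family natural in $y$ which vanishes for all but finitely many $y\in{I}$. Then for every $x\in\cC$
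\[
\sum_{t\in{I}}d(t)^2(\id_{ux}\tens\tr_t)(G_{xt})=\Bigl(\sum_{y\in{I}}d(y)^2(\id_u\tens\tr_y)(G_y)\Bigr)\tens1_x.
\]
The mirror image of this formula holds for natural families $G_y\in\End(yu)$.
\end{lemma}

\begin{proof}
We may assume that $G$ is supported at a single $y\in{I}$. For each $t\in{I}$ let $v$ run through a maximal family of isometries $y\to{xt}$ with orthogonal ranges. Then $G_{xt}=\sum_v(1\tens{v})G_y(1\tens{v^*})$.

Put $w=(1_{\bar{x}}\tens{v^*})(R_x\tens1_t)\colon{t}\to\bar{x}y$. By Frobenius reciprocity the morphisms $(d(t)/d(y))^{1/2}w$ form a maximal family of isometries $t\to\bar{x}y$ with orthogonal ranges. Hence
\[
\sum_t\sum_vd(t)\,ww^*=d(y)1_{\bar{x}y}.
\]
Also $v^*=(\bar{R}_x^*\tens1_y)(1_x\tens{w})$. Therefore
\[
(1\tens{v})G_y(1\tens{v^*})=(1_{ux}\tens{w^*})G'(1_{ux}\tens{w}),\qquad
G'=(1_u\tens\bar{R}_x\tens1_y)G_y(1_u\tens\bar{R}_x^*\tens1_y).
\]
By cyclicity of the partial trace,
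\[
\sum_td(t)(\id\tens\Tr_t)(G_{xt})=d(y)(\id_{ux}\tens\Tr_{\bar{x}y})(G')
=d(y)(\id_u\tens\Tr_y)(G_y)\tens(\id_x\tens\Tr_{\bar{x}})(\bar{R}_x\bar{R}_x^*).
\]
The last factor equals $1_x$ by the conjugate equations. The mirror image follows by reversing the tensor product.
\end{proof}

\end{document}
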